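\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Ex}{\mathbb E}
\newcommand{\dd}{\,d}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\capa}{cap}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt,topsep=4pt}

\begin{document}

\title[The minimum modulus problems of Littlewood and Wiman]
{The minimum modulus problems of Littlewood and Wiman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
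We determine how small the minimum modulus of an entire function can be,
in terms of its maximum modulus, on all large circles. The answer is a
necessary and sufficient integral condition. It shows that the best
constant in Hayman's minimum modulus theorem of 1952 is $2$. For
functions of order $\rho$, we prove that the best exponent in
Littlewood's problem is
$2\log\rho-2\log\log\log\rho+4\log2-2+o(1)$ as $\rho\to\infty$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

For an entire function $f$, put
\[
 M(r,f)=\max_{|z|=r}|f(z)|,\qquad L(r,f)=\min_{|z|=r}|f(z)|.
\]
The $k$th iterate of the logarithm is denoted by $\log_k$. The order and
the lower order of $f$ are the upper and lower limits of
$\log_2M(r,f)/\log r$.

In 1908 Littlewood \cite{Lit08} proved that nonconstant entire functions
of finite order $\rho$ satisfy
\begin{equation}\label{eq:littlewood}
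 \limsup_{r\to\infty}\frac{\log L(r,f)}{\log M(r,f)}\ge-C(\rho),
\end{equation}
where the constant depends only on $\rho$. Let $C(\rho)$ be the least
such constant. The $\cos\pi\rho$ theorem of Valiron and Wiman gives
$C(\rho)=-\cos\pi\rho$ for $\rho\le1$; see \cite[Ch.~6]{Hay89}. For
faster growth, the exponential function suggested the following
statement.

\begin{conj}[Wiman]\label{conj:wiman}
For every nonconstant entire function $f$ and every $\varepsilon>0$,
there are arbitrarily large $r$ with $L(r,f)>M(r,f)^{-1-\varepsilon}$.
\end{conj}

Beurling \cite{Beu49} proved the corresponding inequality for the values
of $|f|$ on any fixed ray. Hayman \cite{Hay52} disproved
Conjecture~\ref{conj:wiman}. He showed that
\begin{equation}\label{eq:hayman-finite}
 0.09\log\rho<C(\rho)<2.19\log\rho
\end{equation}
for large $\rho$, and that functions of infinite order satisfy
\begin{equation}\label{eq:hayman-infinite}
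 \limsup_{r\to\infty}
 \frac{\log L(r,f)}{\log M(r,f)\,\log_3M(r,f)}\ge-2.19,
\end{equation}
where $2.19$ cannot be replaced by a number less than $0.09$. Fryntov
\cite{Fry94} proved that $C(\rho)>1$ for every $\rho>1$. The
determination of these constants belongs to the minimum modulus problems
in \cite[Ch.~2]{HL19}. We know of no earlier improvement of
\eqref{eq:hayman-finite} or \eqref{eq:hayman-infinite}.

The underlying question is how small a function can be on a set that
meets every circle $|z|=r$ and is otherwise unrestricted. Fuchs's
conjecture on the deficiency $\delta(0,f'/f)$ leads to a question of the
same kind. Eremenko and Zhang \cite{EZ26} recently refuted that
conjecture with a self-similar family of disjoint disks meeting every
circle. We take such families as our starting point, and show that
suitably packed ones are extremal for the minimum modulus.

Our first theorem identifies the inequalities that can take the place of
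Conjecture~\ref{conj:wiman}.

\begin{thm}\label{thm:criterion}
Let $\psi:[1,\infty)\to[2,\infty)$ be nondecreasing, with
$\psi(2t)-\psi(t)$ bounded. The following conditions are equivalent.
\begin{enumerate}
\item For every transcendental entire function $f$, there are
arbitrarily large $r$ such that
\begin{equation}\label{eq:psi-inequality}
 \log L(r,f)>-\psi\bigl(\log_2M(r,f)\bigr)\log M(r,f).
\end{equation}
\item $\displaystyle
 \int_1^\infty\frac{e^{-\psi(t)/2}}{\log\psi(t)}\dd t<\infty$.
\end{enumerate}
\end{thm}

Consequently, \eqref{eq:hayman-infinite} holds with $-2$ on the right,
and equality occurs for some $f$. The test separates much closer bounds
as well. With $L=L(r,f)$ and $M=M(r,f)$, every transcendental entire
function satisfies
\[
 \log L>-\bigl(2\log_3M+2\log_4M+a\log_5M\bigr)\log M
\]
for some arbitrarily large $r$ if and only if $a>0$.

Our second theorem solves Littlewood's problem up to an error that tends
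to zero as the order increases.

\begin{thm}\label{thm:finite}
As $\rho\to\infty$,
\begin{equation}\label{eq:main}
 C(\rho)=2\log\rho-2\log_3\rho+4\log2-2+o(1).
\end{equation}
The same formula holds for the least constant in \eqref{eq:littlewood}
in the class of functions of lower order at most $\rho$.
\end{thm}

We do not determine $C(\rho)$ exactly for any individual $\rho>1$.

\medskip
\noindent\textbf{Sketch of the proof.}
That the problem depends on the number of zeros in small disks goes back
to Hayman \cite{Hay52}. In the coordinate $w=x+iy=\rho\log z$, a
normalization of $\log|f|$ is a subharmonic function $U\le e^x$ on a
cylinder of circumference $2\pi\rho$. Suppose that $U\le-qe^x$ somewhere
on every vertical circle, where $q$ is large. We show that a small disk
centered at $x_0+iy_0$ carries Riesz mass at most about $2e^{x_0}$.
Such a cluster accounts for a set of $x$ of length at most about
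$8e^{-1-q/2}$, and only clusters of almost maximal mass matter. Each of
these forces $U$ to be close to $-e^x\cos(y-y_0)$ in a rectangle to its
left, of height $2\pi$ and length about $2\log q$. The rectangles cannot
overlap substantially. Comparing areas, we find that $\rho$ is
asymptotically at least
\begin{equation}\label{eq:Lambda}
 \Lambda(q):=\frac e4\,e^{q/2}\log q .
\end{equation}
The hypothesis actually involves $\max_yU$ in place of $e^x$, and a
relative difference of size $1/q$ between the two would change the
answer. A random walk argument supplies an interval on which this
difference has no effect on average.

For the examples, we fill the cylinder with such rectangles, and in each
of them we move Riesz mass of $e^x$ onto a short horizontal slit. The
scheme of modifying a subharmonic function in disjoint disks and then
applying H\"ormander's theorem is taken from \cite[Section~6]{EZ26}.

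\medskip
\noindent\textbf{Organization of the paper.}
Notation and tools are collected in Section~\ref{sec:prelim}. In
Section~\ref{sec:clusters} we state a local estimate,
Proposition~\ref{prop:local}, and study a single cluster. Different
clusters are compared in Section~\ref{sec:rectangles}. In
Section~\ref{sec:counting} we prove the local estimate and deduce the
lower bounds for the minimum modulus. The examples are constructed in
Section~\ref{sec:examples}.

\section{Conventions and preliminary lemmas}\label{sec:prelim}

We write $dA$ for area, $|E|$ for the Lebesgue measure of $E\subset\R$,
and $\capa$ for logarithmic capacity. Riesz measures are normalized so
that $\log|z|$ has mass one. Throughout,
\[
 \D=\{\zeta:|\zeta-1|<1\},\qquad
 H(\zeta)=2\Rea\frac1\zeta-1=\frac{1-|\zeta-1|^2}{|\zeta|^2}.
\]
Thus $|\zeta|^2\le2\Rea\zeta$ in $\D$, with equality on $\partial\D$.
The Green function of $\D$ is
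\begin{equation}\label{eq:green}
 G(\zeta,\xi)=\frac12\log\left(1+
 \frac{(1-|\zeta-1|^2)(1-|\xi-1|^2)}{|\zeta-\xi|^2}\right),
\end{equation}
and $G\nu$ denotes the Green potential of a measure $\nu$.

We use the following classical results.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item\label{fact:harnack} \emph{The weak Harnack inequality.} If $p\ge0$
is superharmonic in a disk and $Q$ is a smaller concentric closed disk,
then the mean of $p$ over $Q$ is at most a constant times $\min_Qp$. The
constant depends only on the ratio of the radii.
\item\label{fact:peaks} \emph{P\'olya peaks} \cite{Edr65,DS72}. If $f$
is transcendental and has finite lower order $\lambda$, there are
$r_k\to\infty$ and $\varepsilon_k\downarrow0$ such that
\[
 \log M(r,f)\le(1+\varepsilon_k)(r/r_k)^\lambda\log M(r_k,f)
 \qquad(\varepsilon_kr_k\le r\le r_k/\varepsilon_k).
\]
\item\label{fact:kjellberg} \emph{Kjellberg's theorem} \cite{Kje60}. If
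$f$ has lower order $\lambda<1$, the left side of \eqref{eq:littlewood}
is at least $\cos\pi\lambda$.
\item\label{fact:hormander} \emph{H\"ormander's theorem}
\cite[Theorem~4.4.4]{Hor90}. If $u$ is continuous and subharmonic in
$\C$, there is an entire function $f$ with $f(0)=1$ and
$\int_\C|f|^2e^{-2u}(1+|z|^2)^{-3}\dd A<\infty$.
\end{enumerate}

The first lemma converts a lower bound for a potential into an upper
bound for a length.

\begin{lem}\label{lem:capacity}
Let $E\subset\C$ be compact. If $\phi:E\to\R$ is $\kappa$-Lipschitz,
then $|\phi(E)|\le4\kappa\capa E$. If $\capa E>0$, and a compactly
supported positive measure $\nu$ of mass $m$ satisfies
$\int\log|\zeta-\xi|^{-1}\dd\nu(\xi)\ge A$ for $\zeta\in E$, then
$m\log(1/\capa E)\ge A$.
\end{lem}

\begin{proof}
The first assertion follows from
\cite[Theorems~5.3.1 and~5.3.2]{Ran95}. For the second, integrate
against the equilibrium measure of $E$. By Frostman's theorem, the
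potential of that measure is at most $\log(1/\capa E)$ everywhere.
\end{proof}

Let $\xi$ be uniformly distributed on $\partial\D$, and put
$Y=2\log|\xi|$. Let $S_n$ be a sum of $n$ independent copies of $Y$,
with $S_0=0$. For a bounded Borel function $g$ on $\R$, define
\[
 Kg(x)=\Ex\,g(x+Y).
\]

\begin{lem}\label{lem:walk}
The variable $Y$ has mean zero and finite variance. Also $Y\le2\log2$,
and $Y<-s$ with probability $O(e^{-s/2})$. There is $c>0$ such that, for
all large $n$, the density of $S_n$ is at least $c/\sqrt n$ on
$[0,\sqrt n]$.
\end{lem}

\begin{proof}
The mean vanishes by Jensen's formula. We may write
$Y=2\log(2\cos\phi)$ with $\phi$ uniform on $[0,\pi/2]$. Hence the
density of $Y$ is $O(e^{y/2})$ as $y\to-\infty$, and its only
singularity is an inverse square root at $2\log2$. It belongs to
$L^{3/2}$, so $S_3$ has a bounded density by Young's inequality. Under
this condition, the density of $S_n/\sqrt n$ converges uniformly to a
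normal density \cite[Ch.~VII, Theorem~7]{Pet75}.
\end{proof}

We finish with two reductions. Condition (ii) of
Theorem~\ref{thm:criterion} says that
$\int^\infty dt/\Lambda(\psi(t))$ converges. This is unaffected by a
bounded change in $\psi$. The function $\int_t^{et}\psi(s)\dd s/s$
differs from $\psi$ by a bounded amount. After adding a constant to it,
we may therefore replace $\psi$, for large $t$, by either a minorant or
a majorant that is locally Lipschitz and satisfies
\begin{equation}\label{eq:psi-regular}
 0\le\psi'(t)=O(1/t),\qquad\text{and hence}\qquad\psi(t)=O(\log t).
\end{equation}
Next, division of $f$ by a power of $z$ decreases both $L(r,f)$ and
$M(r,f)$ for $r>1$. So, in proving \eqref{eq:psi-inequality}, or
\eqref{eq:littlewood} with a positive constant, we may assume that
$f(0)\ne0$.

\section{Clusters of zeros and their radial projections}
\label{sec:clusters}

Both lower bounds for the minimum modulus will follow from one statement
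about a single annulus.

\begin{prop}\label{prop:local}
For every $\varepsilon\in(0,1)$ there is $q_0$ with the following
property. Let $q\ge q_0$, $\lambda>0$ and $S>0$. Let $f$ be entire, and
put
\[
 U(w)=S^{-1}\log|f(e^{w/\lambda})|,\qquad
 B(x)=\max_{y\in\R}U^+(x+iy).
\]
Suppose that
\begin{enumerate}
\item $B(0)\ge1-q^{-2}$, and $B(x)\le e^x$ for $|x|\le q^2$;
\item $\log|f(0)|\ge-Se^{-q^2}$;
\item $\min_yU(x+iy)\le-qB(x)$ whenever $|x|\le q^2$ and
$B(x)\ge e^x/2$.
\end{enumerate}
Then $\lambda\ge(1-\varepsilon)\Lambda(q)$.
\end{prop}

These hypotheses remain in force until the proposition is proved in
Section~\ref{sec:counting}. Until then, $q$ is sufficiently large, and
the symbols $O$ and $o$ refer to $q\to\infty$, uniformly in $f$,
$\lambda$, $S$ and the points considered. Replacing $f(z)$ by $f(z^k)$
and $\lambda$ by $k\lambda$ does not change $U$. We may therefore assume
that
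\[
 10\le\lambda\le\Lambda(q)\le e^q.
\]
Fix the parameters
\[
 a=e^{-2q},\qquad\delta=q^{-2},\qquad\ell=(\log q)^2,\qquad
 \eta=\ell/q,\qquad\eta_1=\ell^6/q.
\]

Put $g(x)=e^{-x}B(x)$ for $|x|\le q^2$, and $g(x)=0$ otherwise. Then
$0\le g\le1$. Since $B$ is convex and nondecreasing, we have
$0\le B'(x)\le B(x+1)$. Thus $g$ is $e$-Lipschitz on $|x|\le q^2-1$. By
Lemma~\ref{lem:walk}, the function
\[
 D=Kg-g
\]
satisfies
\begin{equation}\label{eq:D-lipschitz}
 |D(x)-D(x')|=O(|x-x'|+e^{-q})\qquad(|x|,|x'|\le q^2/2).
\end{equation}

To a point $w_0=x_0+iy_0$ with $|x_0|\le q^2/2$ we attach the
subharmonic function
\[
 v(\zeta)=e^{-x_0}U(w_0+2\log\zeta)\qquad(\Rea\zeta>0)
\]
and its Riesz measure $\mu$. Let $\D'=\{\zeta\in\D:|\zeta|\ge e^{-q}\}$.
The last inequality in the next lemma is a truncated version of
B.~Ya.~Levin's formula for a disk tangent to the boundary of a
half-plane; see \cite[Ch.~1]{GO08}.

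\begin{lem}\label{lem:levin}
The function $p(\zeta)=2\Rea\zeta+a^2-v(\zeta)$ is nonnegative and
superharmonic in $\D$. There is $\zeta_*\in\D$ with $|\zeta_*|=a$ and
$b:=\Rea\zeta_*\ge a/2$ such that
\begin{align}
 p(\zeta_*)&\le(2+O(e^{-q}))\,b,\label{eq:p-star}\\
 G(\zeta_*,\zeta)&=(1+O(e^{-q}))\,bH(\zeta)\qquad(\zeta\in\D').
 \label{eq:G-star}
\end{align}
Moreover,
\begin{equation}\label{eq:levin}
 \int_{\D'}H\dd\mu\le2Kg(x_0)+O(e^{-q}).
\end{equation}
\end{lem}

\begin{proof}
By (i) and the monotonicity of $B$,
\begin{equation}\label{eq:v-upper}
 v(\zeta)\le|\zeta|^2g(x_0+2\log|\zeta|)+a^2\qquad(\zeta\in\D).
\end{equation}
Hence $p\ge0$.

Let $x_*=x_0+2\log a\ge-q^2$. By (ii) and Jensen's formula, the mean of
$U$ over a period on the line $\Rea w=x_*$ is at least $-e^{x_*}$. The
nonnegative function $e^{x_*}-U$ therefore has integral at most
$4\pi\lambda e^{x_*}$ over a period. So $U(x_*+iy)\ge-4\lambda e^{x_*}$
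for some $y$ with $|y-y_0|\le\pi/2$. This gives a point $\zeta_*$ with
$|\zeta_*|=a$, $|\arg\zeta_*|\le\pi/4$ and $v(\zeta_*)\ge-4\lambda a^2$.
As $\lambda a\le e^{-q}$, we obtain \eqref{eq:p-star}. Formula
\eqref{eq:G-star} follows from \eqref{eq:green}, because
$1-|\zeta_*-1|^2=2b-a^2$ and $H\le2e^q$ on $\D'$.

Let $h$ be the Poisson integral in $\D$ of the bounded, piecewise
continuous function $|\xi|^2(1-g(x_0+2\log|\xi|))\ge0$. By
\eqref{eq:v-upper} and the minimum principle, $p\ge h$. The Riesz
decomposition then gives $p\ge h+G\mu$. For $|\xi|\ge e^{-q}$, the
Poisson kernel at $\zeta_*$, relative to normalized arclength, is
$2b|\xi|^{-2}(1+O(e^{-q}))$. Consequently,
\[
 h(\zeta_*)\ge2b\bigl(1-Kg(x_0)-O(e^{-q})\bigr).
\]
Evaluating $p\ge h+G\mu$ at $\zeta_*$ proves \eqref{eq:levin}.
\end{proof}

For small $s>0$, put
\[
 V(w_0,s)=\{w_0+2\log\zeta:|\zeta-1|\le s\}.
\]
This set contains the disk $|w-w_0|\le s$ and lies in the disk
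$|w-w_0|\le3s$. For $s\in\{\delta,12\delta\}$, let $\nu$ be the
restriction of $\mu$ to $|\zeta-1|\le s$, and let $m=m_s(w_0)$ be its
mass. Then
\begin{equation}\label{eq:decomposition}
 v(\zeta)=2\Rea\zeta+a^2-G\nu(\zeta)-p_1(\zeta),
\end{equation}
where $p_1=p-G\nu$ is nonnegative and superharmonic in $\D$, and
harmonic for $|\zeta-1|<s$. Since $H=1+O(\delta)$ on the support of
$\nu$, Lemma~\ref{lem:levin} gives
\begin{equation}\label{eq:mass}
 m\le2Kg(x_0)+O(\delta),\qquad
 p_1(\zeta_*)\le(2-m+O(\delta))\,b.
\end{equation}

Suppose that $|x_0|\le q^2/2$ and $g(x_0)\ge1/2$. We call $w_0$
\emph{light} if $m_\delta(w_0)\le2g(x_0)-\eta$, and \emph{heavy}
otherwise. A heavy point is \emph{extremal} if $g(x_0)\ge1-\eta_1$. By
\eqref{eq:mass}, an extremal point satisfies
\begin{equation}\label{eq:extremal-mass}
 m_\delta(w_0)=2+O(\eta_1).
\end{equation}
Finally, define the compact set
\[
 P(w_0,s)=\{\Rea w:\ w\in V(w_0,s),\ U(w)\le-qB(\Rea w)\}.
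\]

\begin{lem}\label{lem:projection}
If $w_0$ is light, then
\begin{equation}\label{eq:light}
 |P(w_0,\delta/2)|\le q^{-10}e^{-q/2}.
\end{equation}
If $w_0$ is heavy, then $D(x_0)\ge-\eta$. If $w_0$ is extremal, then
\begin{equation}\label{eq:heavy}
 |P(w_0,6\delta)|\le\left(\frac8e+o(1)\right)e^{-q/2}e^{qD(x_0)/2}.
\end{equation}
\end{lem}

\begin{proof}
The assertion about heavy points is immediate from \eqref{eq:mass}.

Let $s\in\{\delta,12\delta\}$. The minimum principle in
$s/2<|\zeta-1|<1$ gives
\[
 p_1(\zeta_*)\ge\frac{G(\zeta_*,1)}{\log(2/s)}\min_{|\zeta-1|=s/2}p_1.
\]
Combining this with \eqref{eq:G-star}, \eqref{eq:mass} and Harnack's
inequality in $|\zeta-1|<s$, we obtain
\[
 p_1(\zeta)\le40\,(2-m+O(\delta))\log q\qquad(|\zeta-1|\le s/2).
\]
Let $E$ be the set of $\zeta$ with $|\zeta-1|\le s/2$ for which
$w=w_0+2\log\zeta$ satisfies $U(w)\le-qB(\Rea w)$. On $E$ we have
$v\le-qg(x_0)+O(1/q)$. Also,
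$G(\zeta,\xi)\le\log|\zeta-\xi|^{-1}+s^2$ when both points are within
distance $s$ of $1$. Thus \eqref{eq:decomposition} and
Lemma~\ref{lem:capacity} show that either $\capa E=0$ or
\[
 m\left(\log\frac1{\capa E}-40\log q\right)
 \ge qg(x_0)+2-80\log q-O(1/q).
\]
The right side is positive, so $m$ may be replaced by any
$\bar m\ge\max\{m,1/2\}$. The map $\zeta\mapsto x_0+2\log|\zeta|$ is
$(2+o(1))$-Lipschitz on $E$ and takes $E$ onto $P(w_0,s/2)$. By
Lemma~\ref{lem:capacity} again,
\begin{equation}\label{eq:projection}
 |P(w_0,s/2)|\le(8+o(1))
 \exp\left(-\frac{qg(x_0)+2-40(2-\bar m)\log q}{\bar m}\right).
\end{equation}

For a light point, take $s=\delta$ and $\bar m=2g(x_0)-\eta$. The
fraction in \eqref{eq:projection} is at least $q/2+\ell/4-O(\log q)$,
which proves \eqref{eq:light}.

For an extremal point, take $s=12\delta$, and let
$\bar m=2Kg(x_0)+O(\delta)$ be the bound in \eqref{eq:mass}. Both
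$g(x_0)$ and $Kg(x_0)$ equal $1+O(\eta_1)$. Since $q\eta_1^2\to0$, the
fraction in \eqref{eq:projection} equals
\[
 \frac q2\,\frac{g(x_0)}{Kg(x_0)}+1+o(1)
 =\frac q2-\frac q2D(x_0)+1+o(1).
\]
This proves \eqref{eq:heavy}.
\end{proof}

\section{From extremal clusters to disjoint rectangles}
\label{sec:rectangles}

At an extremal point, \eqref{eq:levin} is almost an equality. This
forces $v$ to be close to $2\Rea\zeta+2\log|1-\zeta|$, even for small
$\zeta$, where the linear terms of this function cancel.

\begin{lem}\label{lem:tail}
Let $Q$ be a fixed compact subset of the right half-plane. If $w_0$ is
extremal and $\ell^7/q\le t\le1/\ell$, then
\[
 \int_Q\bigl|t^{-2}v(t\xi)+\Rea(\xi^2)\bigr|\dd A(\xi)=o(1),
\]
uniformly in $w_0$ and $t$.
\end{lem}

\begin{proof}
Constants in this proof may depend on $Q$. We may assume that $Q$ is a
closed disk containing $1$ in its interior. Fix a slightly larger
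concentric disk with closure in the right half-plane. Its dilate by $t$
lies in $\D'\cap\{|\zeta|\le1/2\}$. We use \eqref{eq:decomposition} with
$s=\delta$.

For $\zeta\in tQ$, the function $G(\zeta,\cdot)$ is positive and
harmonic in the disk of radius $1/2$ about $1$. Harnack's inequality and
\eqref{eq:extremal-mass} give
$G\nu(\zeta)=-(2+O(\eta_1))\log|1-\zeta|$. Hence
\begin{equation}\label{eq:tail}
 v(\zeta)=-\Rea(\zeta^2)+O(\eta_1t+t^3)-p_1(\zeta)\qquad(\zeta\in tQ).
\end{equation}

Comparison with the Green function of the right half-plane shows that
$G(\cdot,t)=O(1)$ on $\partial(tQ)$. Also $G(\zeta_*,t)\ge b/t$ by
\eqref{eq:G-star}. The minimum principle in $\D\setminus tQ$, together
with \eqref{eq:mass} and \eqref{eq:extremal-mass}, now yields
\[
 \min_{tQ}p_1=O\!\left(\frac{p_1(\zeta_*)}{G(\zeta_*,t)}\right)
 =O(\eta_1t).
\]
By \ref{fact:harnack}, the mean of $p_1$ over $tQ$ is $O(\eta_1t)$ as
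well. In view of \eqref{eq:tail}, the integral in the lemma is
$O(\eta_1/t+t)=O(1/\ell)$.
\end{proof}

\begin{lem}\label{lem:separation}
Fix $\varepsilon\in(0,1)$, and put $T_0=2\log(q/\ell^8)$. Let
$w_1=x_1+iy_1$ and $w_2=x_2+iy_2$ be extremal points with
$|w_1-w_2|>6\delta$. If $q$ is large enough in terms of $\varepsilon$,
then
\[
 |x_1-x_2|>T_0\qquad\text{or}\qquad|y_1-y_2|>2\pi-\varepsilon.
\]
\end{lem}

\begin{proof}
Suppose that $0\le x_1-x_2\le T_0$ and $|y_1-y_2|\le2\pi-\varepsilon$.
Put $x'=x_1+2\log(\ell^7/q)$. Both numbers $e^{(x'-x_j)/2}$ lie in
$[\ell^7/q,1/\ell]$. By Lemma~\ref{lem:tail}, the function
\[
 e^{-x'}U(x'+w)+\Rea e^{w-iy_j}
\]
has $L^1$ norm $o(1)$ on the rectangle $|\Rea w|\le1$,
$|\Ima w-y_j|\le\pi-\varepsilon/4$, for $j=1,2$. These rectangles
overlap in a rectangle of height at least $\varepsilon/2$. Subtracting
there, we get $e^{-iy_1}-e^{-iy_2}=o(1)$. Thus $y_1-y_2=o(1)$.

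Now use the function $v$ and the measure $\mu$ attached to $w_1$. The
point $\zeta_2=e^{(w_2-w_1)/2}$ satisfies
\[
 \arg\zeta_2=o(1),\qquad\ell^8/q\le|\zeta_2|\le1.
\]
The set $V(w_2,\delta)$ corresponds to the disk
$|\zeta-\zeta_2|\le\delta|\zeta_2|$. This disk lies in $\D'$, and it is
disjoint from $|\zeta-1|\le\delta$ because $|w_1-w_2|>6\delta$. Its
$\mu$-mass is $|\zeta_2|^2m_\delta(w_2)\ge|\zeta_2|^2$, and
$H\ge1/(2|\zeta_2|)$ on it. The two disks together give
\[
 \int_{\D'}H\dd\mu\ge2-O(\ell^6/q)+\frac{\ell^8}{2q}.
\]
This contradicts \eqref{eq:levin}, since $Kg\le1$.
\end{proof}

\section{Lower bounds for the minimum modulus}\label{sec:counting}

To use \eqref{eq:heavy}, we need an interval much longer than $T_0$ on
which $g$ is close to $1$ and the mean of $D$ is at most $o(1/q)$.

\begin{lem}\label{lem:interval}
There is an interval $I\subset[-2q,2q]$ of length $\ell$ such that
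$D\ge-\eta$ on $I$ and
\begin{equation}\label{eq:interval}
 \int_I(1-g)\dd x=O(\ell^4/q),\qquad
 \int_ID\dd x\le O(\ell/q^2).
\end{equation}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:D-lower}
 D(x_0)\ge-\eta\qquad\text{if }|x_0|\le q^2/2\text{ and }g(x_0)\ge2/3.
\end{equation}
One period of the strip $|\Rea w-x_0|\le\delta/4$ is covered by
$O(\lambda/\delta)$ sets $V(w_0,\delta/2)$ with $\Rea w_0=x_0$. By
(iii), the corresponding sets $P(w_0,\delta/2)$ cover an interval of
length $\delta/2$. If all these points $w_0$ were light, then
\eqref{eq:light} and $\lambda\le\Lambda(q)$ would give
$\delta=O(q^{-8}\log q)$, which is false. So one of them is heavy, and
\eqref{eq:D-lower} follows from Lemma~\ref{lem:projection}.

Put $\beta=\min\{1-g,1/3\}$. Then $K\beta\le\beta+\eta$ on
$|x|\le q^2/2$. This follows from \eqref{eq:D-lower} where $g\ge2/3$,
and is trivial where $\beta=1/3$. Let $n=\lceil\ell^2\rceil$. For
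$j\le n$, Chebyshev's inequality shows that $|S_j|>q^2/2$ with
probability $O(nq^{-4})$. Hence
\[
 \Ex\,\beta(S_{j+1})=\Ex\,(K\beta)(S_j)\le\Ex\,\beta(S_j)+2\eta.
\]
Since $\beta(0)\le q^{-2}$, we get $\Ex\,\beta(S_n)=O(\ell^3/q)$.
Lemma~\ref{lem:walk} and the inequality $1-g\le3\beta$ give
\begin{equation}\label{eq:first-interval}
 \int_0^\ell(1-g)\dd x=O(\ell^4/q).
\end{equation}

Let $\Gamma(x)=\ell^{-1}\int_x^{x+\ell}g$. Choose a point $\hat x$ at
which $\Gamma(x)-x^2/q^2$ attains its maximum over $\R$, and put
$I=[\hat x,\hat x+\ell]$. Then $|\hat x|\le q$ and
$\Gamma(\hat x)\ge\Gamma(0)$. Thus \eqref{eq:first-interval} implies the
first estimate in \eqref{eq:interval}. By maximality and $\Ex\,Y=0$,
\[
 \frac1\ell\int_ID\dd x=\Ex\,\Gamma(\hat x+Y)-\Gamma(\hat x)
 \le\frac{\Ex\,(\hat x+Y)^2-\hat x^2}{q^2}=\frac{\Ex\,Y^2}{q^2},
\]
which is the second estimate. Since $g$ is Lipschitz, the first estimate
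implies that $g\ge2/3$ on $I$. So \eqref{eq:D-lower} applies throughout
$I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $I'=\{x\in I:g(x)\ge1-\eta_1\}$. By \eqref{eq:interval},
$|I\setminus I'|=O(\ell^{-2})$. We work on the cylinder
$\C/2\pi i\lambda\Z$, and consider only points with real part in $I'$.
Each of them is light or extremal.

Choose a maximal family of light points with mutual distances greater
than $\delta/2$. It has $O(\lambda\ell/\delta^2)$ members. By
\eqref{eq:light}, the union of their sets $P(\cdot,\delta/2)$ has
measure $O(q^{-5})$. Remove this union from $I'$, and call the remainder
$J$. Then $|I\setminus J|=O(\ell^{-2})$, and Lemma~\ref{lem:interval}
gives
\[
 \int_JD\dd x\le\int_ID\dd x+\eta|I\setminus J|\le o(1/q).
\]
Therefore
\begin{equation}\label{eq:weighted-length}
 \int_Je^{-qD/2}\dd x\ge\int_J\left(1-\frac q2D\right)dx\ge\ell-o(1).
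\end{equation}

Next choose a maximal family $w_1,\dots,w_N$ of extremal points with
mutual distances greater than $6\delta$. For $x\in J$, hypothesis (iii)
provides a point $w$ with $\Rea w=x$ and $U(w)\le-qB(x)$. By the
definition of $J$, this point is not light. Hence it lies within
distance $6\delta$ of some $w_j$, and $x\in P(w_j,6\delta)$. On that set
$qD=qD(\Rea w_j)+o(1)$, by \eqref{eq:D-lipschitz}. Thus
\eqref{eq:heavy} and \eqref{eq:weighted-length} give
\begin{equation}\label{eq:N-lower}
 N\ge(1-o(1))\,\frac e8\,e^{q/2}\ell.
\end{equation}

By Lemma~\ref{lem:separation}, the rectangles of length $T_0$ and height
$2\pi-\varepsilon$ centered at the points $w_j$ are disjoint on the
cylinder. Comparison of areas gives
\[
 NT_0(2\pi-\varepsilon)\le2\pi\lambda(\ell+T_0).
\]
We have $T_0\sim2\log q$ and $T_0=o(\ell)$. Together with
\eqref{eq:N-lower}, this yields
$\lambda\ge(1-\varepsilon/(2\pi)-o(1))\Lambda(q)$.
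\end{proof}

We now choose the annuli to which the local estimate is applied.

\begin{prop}\label{prop:lower-bounds}
Let $f$ be a transcendental entire function.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\varepsilon$ and $q_0>1$ be as in
Proposition~\ref{prop:local}. If $q\ge q_0$ and
$\log L(r,f)\le-q\log M(r,f)$ for all large $r$, then the lower order of
$f$ is at least $(1-\varepsilon)\Lambda(q)$.
\item If $\psi$ satisfies condition \textup{(ii)} of
Theorem~\ref{thm:criterion}, then \eqref{eq:psi-inequality} holds for
some arbitrarily large $r$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $f(0)\ne0$.

(a) Suppose that the lower order $\lambda$ is finite. By
\ref{fact:kjellberg}, $\lambda\ge1$. Take $r_k$ and $\varepsilon_k$ from
\ref{fact:peaks}. For large $k$, the function $f(r_kz)$ satisfies the
hypotheses of Proposition~\ref{prop:local} with
$S=(1+\varepsilon_k)\log M(r_k,f)$.

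(b) Here $\psi(t)\to\infty$. Passing to a minorant, we may assume
\eqref{eq:psi-regular}. Suppose that \eqref{eq:psi-inequality} fails for
all large $r$. For $t\ge t_0$, where $t_0$ is large, define $X(t)$ by
$\log_2M(e^{X(t)},f)=t$. This function is continuous and increases to
infinity. For each positive integer $k$, let $t_k$ minimize
\[
 X(t)+k\int_t^\infty\frac{ds}{\Lambda(\psi(s))}\qquad(t\ge t_0).
\]
For any fixed $t'$ and all large $k$, the value at $t'+1$ is smaller
than every value on $[t_0,t']$. Hence $t_k\to\infty$. Put
\[
 q=\psi(t_k)-1,\qquad\lambda=\frac{\Lambda(q+1)}k,\qquad
 S=\exp(t_k+q^{-2}).
\]
Then $q\to\infty$ and $q=O(\log t_k)$. By minimality and
\eqref{eq:psi-regular}, for large $k$ and $|\tau|\le2q^2$,
\[
 \lambda\bigl(X(t_k+\tau)-X(t_k)\bigr)
 \ge\int_{t_k}^{t_k+\tau}
 \frac{\Lambda(\psi(t_k))}{\Lambda(\psi(s))}\dd s
 =\tau+O(q^4/t_k)\ge\tau-q^{-2}.
\]
Taking $\tau=x+q^{-2}$, we see that $f(e^{X(t_k)}z)$ satisfies
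hypothesis (i) of Proposition~\ref{prop:local}. Hypothesis (ii) holds
because $Se^{-q^2}\to\infty$. If $|x|\le q^2$ and $B(x)\ge e^x/2$, the
corresponding radius $r$ satisfies $\log_2M(r,f)=t_k+O(q^2)$. So $r$ is
large and $\psi(\log_2M(r,f))\ge q$, which gives (iii). We conclude that
$\Lambda(q+1)/k\ge\Lambda(q)/2$. This is false for large $k$.
\end{proof}

\section{From a radial subharmonic function to the examples}
\label{sec:examples}

In this section $\lambda:\R\to[2,\infty)$ is a nondecreasing, locally
Lipschitz function, constant near $-\infty$, such that
\begin{equation}\label{eq:lambda}
 \frac{\lambda'(t)}{\lambda(t)}=O(1/t)\quad(t\to\infty),\qquad
 \int_0^\infty\frac{dt}{\lambda(t)}=\infty.
\end{equation}
Define $t(z)$ for $z\ne0$, and then $u_0$, by
\[
 \log|z|=\int_0^{t(z)}\frac{ds}{\lambda(s)},\qquad
 u_0(z)=e^{t(z)},\qquad u_0(0)=0.
\]
The divergence in \eqref{eq:lambda} ensures that $u_0$ is defined in the
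whole plane. As a function of $\log|z|$, the quantity $t$ is convex,
with derivative $\lambda(t)$. Thus $u_0$ is continuous and subharmonic,
and its Laplacian in the coordinate $\log z$ is at least
$\lambda(t)^2e^t$.

Let $q_*$ be a sufficiently large absolute constant. For $q\ge q_*$, put
\[
 \theta=\frac1{q\log q},\qquad c=e^{-1-q/2},\qquad
 T=2\log\frac4\theta.
\]
Then
\begin{equation}\label{eq:T-over-c}
 \frac T{8c}\sim\Lambda(q)\qquad(q\to\infty).
\end{equation}
Given $z_0\ne0$, put $t_0=t(z_0)$ and $\lambda_0=\lambda(t_0)$. In the
sector $|\arg(z/z_0)|<\pi/\lambda_0$ we use the coordinate
$\zeta=(z/z_0)^{\lambda_0/2}$. The \emph{well} with center $z_0$ and
depth $q$ is the part of this sector where $|\zeta-1|\le1-\theta/2$. Its
\emph{slit} is the radial segment where $\zeta\in[1-2c,1+2c]$.

On the well, $x=2\log|\zeta|$ ranges over an interval of length less
than $T$. On the slit, it ranges over an interval of length at least
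$8c$. If $q=O(\log t_0)$ and $t_0$ is large, then convexity and
\eqref{eq:lambda} give, on the well,
\begin{equation}\label{eq:well}
 t\ge t_0+x,\qquad t-t_0=(1+O(T/t_0))\,x,\qquad
 \lambda(t)^2\ge(1-\theta)\lambda_0^2.
\end{equation}

\begin{prop}\label{prop:wells}
Consider pairwise disjoint wells with centers $z_k\to\infty$ and depths
$q_k\ge q_*$, where $q_k=O(\log t(z_k))$. There is a transcendental
entire function $f$ with $f(0)=1$ such that
\begin{equation}\label{eq:f-upper}
 \log M(r,f)\le(1+e^{-t(r)/2})\,e^{t(r)}
\end{equation}
for large $r$, and, for large $k$,
\begin{equation}\label{eq:f-slit}
 \log|f(z)|\le-\left(q_k-\frac A{\log q_k}\right)e^{t(z)}
\end{equation}
on the slit of the $k$th well. Here $A$ is an absolute constant.
\end{prop}

\begin{proof}
After discarding finitely many wells, we may assume \eqref{eq:well} for
all of them. The family is locally finite.

\medskip
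\noindent\textbf{Modification in one well.}
Omit the index $k$, put $R=1-\theta$, and define
\[
 \varphi_0(\zeta)=
 \begin{cases}
 R^2\log(|\zeta|^2/R^2)+R^2-|\zeta|^2,&|\zeta|<R,\\
 0,&|\zeta|\ge R.
 \end{cases}
\]
This function replaces the area measure of a disk by a point mass, a
device familiar from interpolation theory \cite{BO95}. It is
nonpositive, it is $C^1$ across $|\zeta|=R$, and
$\Delta\varphi_0\ge-4$ in the sense of distributions. Let $\varphi$ be
its convolution with the equilibrium measure of $[1-2c,1+2c]$. Then
$\varphi$ is continuous, $\varphi\le0$, and $\Delta\varphi\ge-4$. Its
support lies in $|\zeta-1|<1-\theta/2$.

The segment has capacity $c$. At distance at most $d\le c$ from it, its
Green function with pole at infinity is $O(\sqrt{d/c})$. At such points,
\begin{equation}\label{eq:phi-slit}
 \varphi\le R^2\left(2\log\frac cR+1+O\bigl(\sqrt{d/c}\bigr)\right)
 =-q-1+O\left(\frac1{\log q}+\sqrt{d/c}\right).
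\end{equation}
By \eqref{eq:well}, the Laplacian of $u_0$ in the coordinate $\zeta$ is
at least
\[
 \frac{4\lambda(t)^2e^t}{\lambda_0^2|\zeta|^2}\ge4(1-\theta)e^{t_0}
\]
on the well. Put $u=u_0+(1-\theta)e^{t_0}\varphi(\zeta)$ on each well,
with the parameters of that well, and $u=u_0$ elsewhere. Then $u$ is
continuous and subharmonic in $\C$, and $u\le u_0$.

\medskip
\noindent\textbf{Passage to an entire function.}
Let $f$ be given by \ref{fact:hormander}. Write $t=t(z)$, and note that
$\log|z|\le t$ for $|z|\ge1$. For large $|z|$, the submean inequality
for $|f|^2$ on the disk of radius $e^{-t}$ about $z$ gives
\begin{equation}\label{eq:submean}
 \log|f(z)|\le\max_{|z'-z|\le e^{-t}}u(z')+O(t).
\end{equation}
By \eqref{eq:lambda}, $\lambda(t)$ is bounded by a power of $t$. On the
disk in \eqref{eq:submean} we have $u_0=e^t+O(\lambda(t))$, and
\eqref{eq:f-upper} follows.

If $z$ lies on a slit, the image of this disk in the $\zeta$-plane lies
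within distance $d=O(\lambda_0e^{-t})$ of $[1-2c,1+2c]$. As $1/c$ is
also bounded by a power of $t$, we have $\sqrt{d/c}\le1/\log q$ for all
but finitely many wells. On the disk, $u_0=(1+O(c))e^{t_0}$. Now
\eqref{eq:phi-slit} and \eqref{eq:submean} give \eqref{eq:f-slit}.
Finally, $f(0)=1$ and $f(z_k)\to0$, so $f$ is transcendental.
\end{proof}

If $k$ is large and the circle $|z|=r$ meets the $k$th slit, then
\eqref{eq:f-upper} and \eqref{eq:f-slit} imply
\begin{equation}\label{eq:ratio}
 \log L(r,f)\le-\left(q_k-\frac{2A}{\log q_k}\right)\log M(r,f).
\end{equation}
It remains to place the wells so that their slits meet every large
circle.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $\rho$ be large, and take $\lambda\equiv\rho$. Then
$t(z)=\rho\log|z|$, and $t=t_0+x$ on every well. Put
$N=\lfloor\rho\rfloor$, and choose $q$ so that $T=8cN$. By
\eqref{eq:T-over-c}, $\Lambda(q)\sim\rho$. Take wells of depth $q$ with
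centers
\[
 z_k=\exp\frac{8ck+2\pi ij_k}\rho\qquad(k\ge1),
\]
where $j_k\in\{0,\dots,N-1\}$ is the remainder of $k$ modulo $N$. Wells
with different $j_k$ lie in disjoint sectors. For wells with the same
$j_k$, the values $t(z_k)$ differ by at least $T$. So all the wells are
disjoint. Since $t(z_{k+1})-t(z_k)=8c$, their slits meet every large
circle.

Let $f$ be given by Proposition~\ref{prop:wells}. Then
$\log M(r,f)=O(r^\rho)$. Remove from the disk $|z|<2r$ a slit that meets
$|z|=r$. The harmonic measure of this slit at the origin is bounded
below by a positive number depending only on $\rho$. Since $f(0)=1$, the
two-constants theorem and \eqref{eq:f-slit} show that
$r^{-\rho}\log M(2r,f)$ is bounded away from zero for large $r$. Thus
$f$ has order and lower order $\rho$, and \eqref{eq:ratio} gives
$C(\rho)\ge q-2A/\log q$.

Let $C_1(\rho)\ge C(\rho)$ be the least constant for functions of lower
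order at most $\rho$. Polynomials play no role, since for them the limit
in \eqref{eq:littlewood} is $1$. The example and
Proposition~\ref{prop:lower-bounds}(a) give
\[
 (1-o(1))\rho\le\Lambda(C(\rho))\le\Lambda(C_1(\rho))\le(1+o(1))\rho.
\]
Taking logarithms in \eqref{eq:Lambda}, we find that both constants
satisfy
\[
 C=2\log\rho-2\log_2C+4\log2-2+o(1).
\]
Hence $C\sim2\log\rho$ and $\log_2C=\log_3\rho+o(1)$. This proves
\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
By Proposition~\ref{prop:lower-bounds}(b), (ii) implies (i). Suppose
that the integral in (ii) diverges. Passing to a majorant of $\psi+1$,
we may assume that \eqref{eq:psi-regular} holds and that $\psi$ exceeds
any prescribed constant. It then suffices to find a transcendental
entire function $f$ with
\begin{equation}\label{eq:goal}
 \log L(r,f)\le-\bigl(\psi(\log_2M(r,f))-1\bigr)\log M(r,f)
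\end{equation}
for all large $r$.

Put $\lambda(t)=20\Lambda(\psi(t))$ for $t\ge1$, and
$\lambda(t)=\lambda(1)$ for $t<1$. Then \eqref{eq:lambda} holds.
Starting from a large $\tau_1$, define
\[
 q_n=\psi(\tau_n),\qquad\tau_{n+1}=\tau_n+2T_n,
\]
where $T_n$ and $c_n$ are the values of $T$ and $c$ for $q=q_n$. By
\eqref{eq:psi-regular}, $q_{n+1}-q_n\to0$ and $T_{n+1}-T_n\to0$. Let
$J_n=\lceil T_n/(2c_n)\rceil$. By \eqref{eq:T-over-c},
$J_n\le5\Lambda(q_n)=\lambda(\tau_n)/4$. The $n$th layer consists of the
wells of depth $q_n$ whose centers $z_{n,j}$, $0\le j\le J_n$, are given
by
\[
 t(z_{n,j})=\tau_n+4c_nj,\qquad
 \arg z_{n,j}=(-1)^n\left(\frac\pi4+\frac{2\pi j}{\lambda(\tau_n)}\right).
\]

Each of these wells lies within angle less than $\pi/\lambda(\tau_n)$ of
its center, so the wells of one layer are disjoint. Layers of different
parity lie in opposite half-planes. By \eqref{eq:well}, the $n$th layer
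lies where $\tau_n-T_n\le t\le\tau_{n+1}+2$. Since
$\tau_{n+2}-T_{n+2}>\tau_{n+1}+2$ for large $n$, all the wells are
disjoint once finitely many layers are discarded.

By \eqref{eq:well}, the values of $t$ on the slit through $z_{n,j}$
include all numbers within $3c_n$ of $t(z_{n,j})$. Thus the slits of the
$n$th layer meet every circle with $\tau_n\le t(r)\le\tau_{n+1}$. Let
$f$ be given by Proposition~\ref{prop:wells}. For these $r$ and large
$n$, \eqref{eq:ratio} gives
\[
 \log L(r,f)\le-(q_n-1/2)\log M(r,f).
\]
By \eqref{eq:f-upper}, we also have
$\psi(\log_2M(r,f))\le\psi(\tau_{n+1}+1)\le q_n+1/2$. This proves
\eqref{eq:goal}, so (i) fails.
\end{proof}

\end{document}
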